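\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Int}{int}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\Z}{\mathbb Z}

\title{On rank and genus for splittings of $3$--manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Heegaard genus of a closed $3$--manifold can exceed the rank of its
fundamental group. We show that no such discrepancy occurs for incompressible
surfaces. Every splitting $A*_CB$ or $A*_C$ of a closed hyperbolic
$3$--manifold group has a dual incompressible surface whose components have
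genus at most $\frac12\rank C$ and at most $\rank A$. Consequently, in every
closed orientable Haken manifold the least rank of an edge group is twice the
least genus of an incompressible surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected orientable irreducible $3$--manifold and put
$G=\pi_1(M)$. There are two classical ways to turn a surface of genus $g$ in
$M$ into algebra. A Heegaard surface provides $g$ generators of $G$. An
incompressible surface provides a splitting of $G$, as an amalgam or as an
HNN extension, over a subgroup of rank $2g$. In both situations one would like
to return from the algebra to a surface without increasing the genus. The
first problem is due to Waldhausen \cite{Wa}:

\begin{Question}\label{q1}
If $G$ is generated by $n$ elements, is the Heegaard genus of $M$ at most $n$?
\end{Question}

There are counterexamples among Seifert manifolds (Boileau and Zieschang
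\cite{BZ}), other graph manifolds (Weidmann \cite{We}) and hyperbolic
manifolds (Li \cite{Li}). For $n=2$, Boileau and Weidmann \cite{BW} proved that
the answer is positive for a graph manifold if some automorphism of $G$ inverts
both generators; see also Boileau, Jang and Weidmann \cite{BJW}. Such an
automorphism always exists when $M$ is hyperbolic, but the hyperbolic case with
$n=2$ is open, and we do not settle it here. What we settle is the second
problem:

\begin{Question}\label{q2}
If $G$ splits non-trivially over a subgroup generated by $n$ elements, does
$M$ contain an incompressible surface of genus at most $n/2$?
\end{Question}

The construction of Stallings and Waldhausen produces an incompressible
surface dual to a given splitting (see Culler and Shalen
\cite[Proposition~2.3.1]{CS}). The groups of its components are conjugate into
the edge group. This does not bound their genus, since a subgroup can have much
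larger rank than a group containing it. We prove the following.

\begin{Theorem}\label{main}
Let $M$ be a closed orientable hyperbolic $3$--manifold and let $A*_CB$ or
$A*_C$ be a non-trivial splitting of $\pi_1(M)$. Then there is a non-empty
incompressible surface $F\subset M$, dual to the splitting, with
\[
-\chi(F)\le \rank C-2\qquad\text{and}\qquad -\chi(F)\le 2\rank A-2 .
\]
In particular each component of $F$ has fundamental group conjugate into $C$,
and has genus at most $\frac12\rank C$ and at most $\rank A$.
\end{Theorem}

Infinite ranks are allowed, so the second bound applies even if $C$ is not
finitely generated. The non-hyperbolic cases of Question~\ref{q2} are easy, and
we obtain a complete and sharp answer:

\begin{Corollary}\label{cor}
Let $M$ be a closed orientable Haken manifold. The least rank of an edge group
in a non-trivial splitting of $\pi_1(M)$ is twice the least genus of an
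incompressible surface in $M$.
\end{Corollary}

Behind Theorem~\ref{main} is a statement about all actions on trees. If $G$
acts on a tree $T$ without inversions and with finite quotient, let $x(M,T)$ be
the least value of Thurston's complexity $\chi_-$ on surfaces dual to $T$.

\begin{Theorem}\label{covers}
If $M$ is a closed orientable hyperbolic $3$--manifold and $\widehat M\to M$ is
a covering of finite degree $d$, then $x(\widehat M,T)=d\cdot x(M,T)$.
\end{Theorem}

When $G$ acts on a line by translations, $x(M,T)$ is the Thurston norm of a
cohomology class, and Theorem~\ref{covers} is due to Gabai \cite{Ga}. For HNN
extensions, the genus bounds can be deduced from his theorem that the Thurston
norm equals the singular norm. Friedl, Silver and Williams \cite{FSW} proved
the corresponding inequality $\rank C\ge 2g(K)$ for HNN splittings of a knot
group that induce the abelianization. These results rely on a non-zero
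homology class of $M$, and an amalgam does not provide one. Agol, Culler and
Shalen \cite{ACS} obtain embedded incompressible surfaces of bounded genus from
immersed ones, under the assumption that $H_1(M;\Z/2)$ is large. To our
knowledge the general case was not known.

It is easy to find a surface of the right genus in the covering space
corresponding to $C$. The difficulty is that its projection to $M$ may be
singular, and cut and paste at triple points can create spheres and thereby
raise the genus. We minimize first genus and then area, and show that the
translates of the resulting surface do not cross. Subgroup separability allows
us to examine one pair of translates at a time, so triple points never have to
be resolved. The exchange and round-off argument is that of Meeks and Yau
\cite{MY} and of Freedman, Hass and Scott \cite{FHS}. The idea that minimal
walls are nested goes back to Dunwoody \cite{Du}; see also Niblo, Sageev, Scott
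and Swarup \cite{NSSS}. Tollefson and Wang \cite{TW} minimize weight among
norm-minimizing surfaces in a similar way.

\section{Preliminaries}\label{sec:prelim}

Until the proof of Corollary~\ref{cor}, $M=\HH/G$ is a closed orientable
hyperbolic manifold. Covering spaces are connected and carry the lifted metric.
For $C\le G$ we write $M_C=\HH/C$. Homology has coefficients in $\Z/2$.
Surfaces are smooth and embedded unless we say otherwise, and may be
disconnected or empty. For a closed surface $S$ with components $S_i$ we put
$\chi_-(S)=\sum\max\{0,-\chi(S_i)\}$. An \emph{incompressible} surface is a
two-sided surface whose components are $\pi_1$--injective and are not spheres.

We use two deep facts about subgroups of $G$. The first is separability.

\begin{Lemma}\label{lerf}
Let $Z\to Y\to M$ be coverings and let $N\subset Z$ be compact. Then there are
a finite covering $\widehat Y\to Y$ and an embedding $N\to\widehat Y$ that
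commutes with the projections to $Y$.
\end{Lemma}

\begin{proof}
Enlarge $N$ to a compact connected submanifold, and let $C$ be the image of
$\pi_1(N)$ in $\pi_1(Z)$. Then $N$ lifts to $M_C$. As $C$ is finitely
generated, it is an intersection of finite index subgroups of $G$ by Agol
\cite{Ag2}, and hence of finite index subgroups of $\pi_1(Y)$. By Scott
\cite[Lemma~1.4]{Sc} the lift of $N$ projects injectively to some finite cover
of $Y$.
\end{proof}

The second is the tameness theorem of Agol \cite{Ag1} and of Calegari and Gabai
\cite{CG}: if $C\le G$ is finitely generated, then $M_C$ is the interior of a
compact manifold. So every compact subset of $M_C$ lies in the interior of a
\emph{core}, that is, a compact submanifold $N$ whose inclusion is a homotopy
equivalence. Recall that $\chi(\partial N)=2\chi(N)$. Since $M_C$ is
irreducible, $\partial N$ contains no sphere unless $N$ is a ball.

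We also need the following facts about least area maps. They concern
$\pi_1$--injective maps of closed connected orientable surfaces of genus at
least $2$ into a cover $Y$ of $M$.

\begin{enumerate}
\item[(A1)] Each homotopy class contains a map of least area, and this map is a
minimal immersion (Schoen and Yau \cite{SY}, Sacks and Uhlenbeck \cite{SU}; see
\cite[Section~1]{FHS}).
\item[(A2)] A least area map homotopic to an embedding is an embedding or
double covers a one-sided surface. Two least area maps that can be homotoped
apart have disjoint or identical images \cite[Sections~5 and~6]{FHS}.
\item[(A3)] The preimage in $\HH$ of an embedded least area surface consists of
\emph{minimizing planes}: properly embedded planes in which every subdisk has
least area among all singular disks with the same boundary
\cite[Section~3]{FHS}.
\item[(A4)] Two distinct connected properly embedded minimal surfaces are
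transverse except at isolated points. Near such a point one is the graph over
the other of a function that is $C^1$--equivalent to $\operatorname{Re}z^n$ for
some $n\ge2$ \cite[Section~1]{FHS}.
\item[(A5)] For each genus, $G$ contains only finitely many conjugacy classes
of surface subgroups (Thurston \cite[Section~8.8]{Th1}). So least area maps of
bounded genus have only finitely many different areas.
\end{enumerate}

It does not matter here that $Y$ may be non-compact. A map to $Y$ has least
area exactly when its projection to $M$ does. Moreover the surfaces and
homotopies in (A2) lie in a compact set, which embeds in a finite cover of $M$
by Lemma~\ref{lerf}.

Let now $G$ act without inversions on a simplicial tree $T$, with edges of
length $1$ and with $T/G$ finite. We denote stabilizers by $G_e$ and $G_v$, and
the midpoint of an edge $e$ by $m_e$. The closures of the two components of
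$T-\{m_e\}$ are the \emph{half-trees} of $e$. A \emph{resolution} is an
equivariant map $u\colon\HH\to T$ that is transverse to all midpoints; such
maps exist because $T$ is contractible. Put $\widetilde F_e=u^{-1}(m_e)$. The
image $F$ of $\bigcup_e\widetilde F_e$ in $M$ is a closed two-sided surface,
and we call it \emph{dual} to $T$. It is the disjoint union of copies of the
surfaces
\[
F_e=\widetilde F_e/G_e\subset M_{G_e},
\]
one for each orbit of edges. It is non-empty unless $G$ fixes a vertex. A
surface is dual to a splitting if it is dual to the Bass--Serre tree.

\begin{Lemma}\label{cocompact}
Let $u$ and $u'$ be resolutions, $e$ an edge and $v$ a vertex.
\begin{enumerate}
\item The set of $z\in\HH$ with $m_e\in[u(z),u'(z)]$ is relatively compact
modulo $G_e$.
\item The set of $z\in\HH$ with $d(u(z),v)\le\frac12$ is compact modulo $G_v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
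Choose a compact set $D$ with $GD=\HH$ and a finite subtree $T_0$ containing
$u(D)\cup u'(D)$. If a point of $gD$ lies in the first set, then $g^{-1}e$ is
an edge of $T_0$. So $g$ belongs to one of finitely many cosets $G_eg_i$. The
second set is closed, and the same argument applies to it with $v$ in place of
$e$.
\end{proof}

\section{Minimal cuts}\label{sec:cuts}

In this section we choose good representatives for the surfaces $F_e$ and prove
an exchange lemma for them.

Let $Y$ be a cover of $M$. A \emph{region} in $Y$ is a closed subset that is a
smooth submanifold of codimension $0$. Two regions are \emph{equivalent} if
their symmetric difference is relatively compact. A \emph{cut} is a region with
compact boundary. If $U$ is a cut and a closed surface $S$ is homologous to
$\partial U$, then $S$ bounds a cut equivalent to $U$: add to $U$, modulo $2$,
a compact chain with boundary $S+\partial U$. The \emph{complexity} of a cut is
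\[
c(U)=\bigl(\chi_-(\partial U),\ \area(\partial U)\bigr)\in\mathbb R^2,
\]
and we order $\mathbb R^2$ lexicographically. A cut is \emph{minimal} if no
equivalent cut has smaller complexity.

\begin{Lemma}\label{exist}
Every cut is equivalent to a minimal cut. Each boundary component of a minimal
cut is incompressible, has genus at least $2$, and has least area in its
homotopy class.
\end{Lemma}

\begin{proof}
Let $S$ be the boundary of a cut that minimizes $\chi_-$ in the given
equivalence class. Spheres in $Y$ bound balls and tori compress to spheres. So
all such components of $S$ are null-homologous, and we discard them. The
remaining surface is incompressible, since a compression would lower $\chi_-$.
For the same reason no non-empty union of its components is null-homologous.

Replace each component by a least area map. A double cover of a one-sided
surface is null-homologous modulo $2$, and two embeddings with the same image
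are homologous. Hence, by (A2), the new maps are disjoint embeddings. They
bound a cut in the given class with the same value of $\chi_-$. The area has
not gone up, and it has gone down unless $S$ already had the properties stated
in the lemma. By (A5) only finitely many areas arise in this way, so the
minimum is attained.
\end{proof}

We need a version of minimality for regions with non-compact boundary. A
\emph{variation} of a region $U$ is an equivalent region $V$ such that every
component of $\partial V$ either is a component of $\partial U$ or contains a
loop that is essential in $M$. Choose a compact submanifold $N$, with boundary
transverse to $\partial U$, whose interior contains the closure of the
symmetric difference of $U$ and $V$. The pair
\begin{multline*}
\delta(U,V)=\bigl(\chi(\partial U\cap N)-\chi(\partial V\cap N),\\
\area(\partial V\cap N)-\area(\partial U\cap N)\bigr)
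\end{multline*}
does not depend on $N$. We call $U$ \emph{tight} if the preimage of
$\partial U$ in $\HH$ consists of minimizing planes and $\delta(U,V)\ge(0,0)$
for every variation $V$. The closure of the complement of a tight region is
tight.

Minimal cuts are tight. Indeed the first condition holds by (A3). The boundary
of a variation $V$ of a minimal cut $U$ contains no sphere, so
$\delta(U,V)=c(V)-c(U)\ge(0,0)$.

\begin{Lemma}\label{exchange}
Let $U_1$ and $U_2$ be tight regions in a cover $Z$ of $M$ such that
$\Int U_1\cap\Int U_2$ is relatively compact. Then a component of
$\partial U_1$ and a component of $\partial U_2$ are either disjoint or equal.
\end{Lemma}

\begin{proof}
Let $\Delta$ be the closure of $\Int U_1\cap\Int U_2$. Let $\Gamma$ be the set
of points where a component of $\partial U_1$ meets a different surface that is
a component of $\partial U_2$. We assume $\Gamma\ne\emptyset$ and seek a
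contradiction.

By (A4), $\Gamma$ is a graph, possibly with circle components, whose vertices
are the points of tangency. At a transverse point one of the four quadrants
lies in $\Delta$. So $\Gamma\subset\Delta$, and $\Gamma$ is a finite graph. Fix
a transverse point $p\in\Gamma$.

The preimage of $\Gamma$ in $\HH$ contains no circle. Such a circle would bound
disks in two distinct minimizing planes, and these disks would have equal area.
Substituting one disk for the other inside a larger disk would give a least
area disk with a crease. This is impossible, because rounding a crease lowers
area.

Given $\varepsilon>0$ we perturb $U_2$ to a region $U_2'$ by a compactly
supported isotopy that changes the area of the boundary by less than
$\varepsilon$ and is the identity on a fixed neighborhood of $p$. The isotopy
has two parts.
\begin{itemize}
\item Near each vertex of $\Gamma$ we subtract a small constant, multiplied by
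a bump function, from the function in (A4). The $2n$ half-edges at the vertex
are then joined in pairs, and no new circle appears.
\item A common component of $\partial U_1$ and $\partial U_2$ either has both
regions on the same side, in which case it lies in $\Delta$ and is closed, or
is disjoint from $\Delta$. We push those of the first kind slightly off
themselves and leave the others alone.
\end{itemize}
The closure $\Delta'$ of $\Int U_1\cap\Int U_2'$ is a compact manifold with
corners. Its boundary is the union of surfaces $P_1\subset\partial U_1$ and
$P_2\subset\partial U_2'$, which meet transversely along a family $\Gamma'$ of
circles. Each of these circles follows a closed path in $\Gamma$ that uses no
edge twice. By the previous paragraph it is therefore essential in $M$.

Let $V_1$ and $V_2$ be the closures of $U_1-\Delta'$ and $U_2'-\Delta'$, with
corners rounded. Their boundaries arise from $\partial U_1$ and
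$\partial U_2'$ by exchanging $P_1$ and $P_2$. A component of $\partial V_i$
that is not a component of $\partial U_i$ either contains a copy of a circle of
$\Gamma'$, or is isotopic to a closed component of $\partial U_1$ or
$\partial U_2$. In both cases it contains an essential loop. So $V_i$ is a
variation of $U_i$.

The first coordinates of $\delta(U_1,V_1)$ and $\delta(U_2,V_2)$ are
$\chi(P_1)-\chi(P_2)$ and its negative. By tightness both vanish, and so both
second coordinates are non-negative. On the other hand, rounding the corners
near $p$ saves an amount of area $\eta>0$ that is independent of $\varepsilon$,
and the remaining corners can be rounded without increasing area. The sum of
the second coordinates is therefore less than $\varepsilon-\eta$. For small
$\varepsilon$ this is a contradiction.
\end{proof}

\section{Cuts in covering spaces}\label{sec:covers}

We show next that minimality survives in covering spaces, first in finite ones
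and then in all of them.

\begin{Lemma}\label{finite}
The preimage of a minimal cut under a finite covering $\widehat Y\to Y$ is a
minimal cut.
\end{Lemma}

\begin{proof}
Taking preimages multiplies complexities by the degree. So it suffices to prove
the assertion for some further finite cover, and we may assume that the
covering is regular. Let $d$ be its degree, let $U\subset Y$ be a minimal cut
and let $\widehat U$ be its preimage. Let $\mathcal M$ be the set of minimal
cuts equivalent to $\widehat U$. It is non-empty and invariant under the deck
group.

Let $V,V'\in\mathcal M$. We apply Lemma~\ref{exchange} to $V$ and the closure
of the complement of $V'$, and find that components of $\partial V$ and
$\partial V'$ are disjoint or equal. Hence $V\cup V'$ and the closure $V''$ of
$\Int V\cap\Int V'$ are cuts, both equivalent to $\widehat U$. A surface that
is a component of just one of $\partial V$ and $\partial V'$ belongs to just
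one of the two new boundaries. A common component belongs to both or to
neither. Thus
\[
c(V\cup V')+c(V'')\le c(V)+c(V'),
\]
and it follows that $V\cup V'\in\mathcal M$.

Consequently the union $W$ of all deck translates of a member of $\mathcal M$
lies in $\mathcal M$. Being invariant, $W$ is the preimage of a cut equivalent
to $U$. So $c(W)\ge d\cdot c(U)=c(\widehat U)$, which shows that $\widehat U$
is minimal.
\end{proof}

\begin{Lemma}\label{infinite}
The preimage of a minimal cut under an arbitrary covering $Z\to Y$ is tight.
\end{Lemma}

\begin{proof}
Let $U\subset Z$ be the preimage and let $V$ be a variation of $U$. The closure
$K$ of $\partial V-\partial U$ is compact, so it meets finitely many components
of $\partial V$. None of these is a component of $\partial U$. In each of them
choose a compact connected subsurface that contains an essential loop and all
points of $K$ in that component. Take the submanifold $N$ in the definition of
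$\delta(U,V)$ so large that it contains these subsurfaces.

By Lemma~\ref{lerf} we may regard $N$ as a submanifold of a finite cover
$\widehat Y$ of $Y$. The preimage $\widehat U\subset\widehat Y$ of the given
cut meets $N$ in $U\cap N$. Replacing this part by $V\cap N$ gives a region
$\widehat V$. By the choice of $N$ it is a variation of $\widehat U$. Now
$\widehat U$ is minimal by Lemma~\ref{finite}, so
\[
\delta(U,V)=\delta(\widehat U,\widehat V)\ge(0,0).
\]
The condition on planes holds by (A3).
\end{proof}

\section{Dual surfaces of hyperbolic manifolds}\label{sec:dual}

In this section we assemble minimal cuts into a dual surface.

Fix a resolution $u$. For a half-tree $H$ of an edge $e$, the region
$u^{-1}(H)/G_e$ is a cut in $M_{G_e}$ with boundary $F_e$. By
Lemma~\ref{cocompact} its equivalence class does not depend on $u$. Let $x(e)$
be the value of $\chi_-$ on the boundary of a minimal cut in this class. This
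is the least value of $\chi_-$ on surfaces in $M_{G_e}$ homologous to $F_e$,
and it depends only on the orbit of $e$.

\begin{Proposition}\label{formula}
We have $x(M,T)=\sum_{e\in T/G}x(e)$, and this value is attained by an
incompressible dual surface.
\end{Proposition}

Every dual surface satisfies $\chi_-(F)=\sum\chi_-(F_e)\ge\sum x(e)$. So we
have to construct an incompressible dual surface with $\chi_-(F)\le\sum x(e)$.

For one edge $e$ in each orbit and one of its half-trees $H$, choose a minimal
cut equivalent to $u^{-1}(H)/G_e$. Let $R_e$ be its boundary and let
$U_H\subset\HH$ be its preimage. To the other half-tree of $e$ we assign the
closure of the complement of $U_H$. As $G$ acts without inversions, the rule
$U_{gH}=gU_H$ extends this assignment to all half-trees. We write
$\widetilde R_e=\partial U_H$, and we write $\Delta_e$ for the closure of the
symmetric difference of $U_H$ and $u^{-1}(H)$. The set $\Delta_e$ is compact
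modulo $G_e$.

\begin{Lemma}\label{nocross}
For any two edges $e$ and $e'$, a component of $\widetilde R_e$ and a component
of $\widetilde R_{e'}$ are disjoint or equal.
\end{Lemma}

\begin{proof}
We may assume that $e\ne e'$ and that $R_e$ and $R_{e'}$ are non-empty. By
minimality $F_e$ and $F_{e'}$ are then non-empty too. Choose $\rho$ such that
$\Delta_e$ lies within distance $\rho$ of $\widetilde F_e$ and $\Delta_{e'}$
lies within distance $\rho$ of $\widetilde F_{e'}$. Let $H$ and $H'$ be the
half-trees of $e$ and $e'$ that are disjoint.

We claim that every $z\in U_H\cap U_{H'}$ lies within distance $\rho$ of both
$\widetilde F_e$ and $\widetilde F_{e'}$. Since $u(z)$ cannot belong to both
$H$ and $H'$, we may assume that $z\in\Delta_e$. So a path of length at most
$\rho$ joins $z$ to $\widetilde F_e$. If $z\in\Delta_{e'}$ the claim follows.
Otherwise $u(z)\in H'$, while the other end of the path is mapped to
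$m_e\notin H'$. The path then meets $\widetilde F_{e'}$, and the claim follows
again.

Thus $U_H\cap U_{H'}\subset G_eD\cap G_{e'}D$ for some compact set $D$. This
intersection is compact modulo $C=G_e\cap G_{e'}$. To see this, note that
$g\in G_e$ and $g'\in G_{e'}$ with $gD\cap g'D\ne\emptyset$ give only finitely
many products $g^{-1}g'$, and that two pairs with the same product differ by
left multiplication by an element of $C$.

The regions $U_H/C$ and $U_{H'}/C$ in $M_C$ are tight by Lemma~\ref{infinite},
and their intersection is compact. By Lemma~\ref{exchange} their boundary
components are disjoint or equal, and the same then holds for the lifts to
$\HH$.
\end{proof}

It follows that $\widetilde\Sigma=\bigcup_e\widetilde R_e$ is a locally finite
disjoint union of planes. Its image is a closed embedded surface
$\Sigma\subset M$. The components $\Sigma_i$ of $\Sigma$ are
$\pi_1$--injective, but they may be one-sided. For a plane $\Pi$ over
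$\Sigma_i$ let $n_i$ be the number of edges $e$ with
$\Pi\subset\widetilde R_e$. The projection
$\bigsqcup_{e\in T/G}R_e\to\Sigma$ is a covering, of degree $n_i$ over
$\Sigma_i$. Hence
\begin{equation}\label{count}
\sum_i n_i\,|\chi(\Sigma_i)|=\sum_{e\in T/G}x(e).
\end{equation}

We call the components of $\HH-\widetilde\Sigma$ \emph{chambers}. A chamber
$\omega$ selects one half-tree of each edge, namely the half-tree $H$ with
$\omega\subset U_H$. The selected half-trees need not have a vertex in common.
The next lemma repairs this at no cost. Its proof is the usual circumcenter
construction in a tree.

\begin{Lemma}\label{center}
There is an equivariant map $\omega\mapsto p_\omega$ from chambers to vertices
and edge midpoints of $T$ such that $d(p_\omega,p_{\omega'})\le n_i$ whenever
$\omega$ and $\omega'$ are adjacent along a plane over $\Sigma_i$.
\end{Lemma}

\begin{proof}
For a vertex $v$ let $f_\omega(v)$ be the number of half-trees that are
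selected by $\omega$ and do not contain $v$. This number is finite. Indeed, a
point $z\in\omega$ lies in only finitely many of the sets $\Delta_e$. For every
other edge the selected half-tree contains $u(z)$, and only finitely many
midpoints lie on the segment $[u(z),v]$.

Each edge between two vertices $v$ and $v'$ contributes to $f_\omega(v)$ or to
$f_\omega(v')$. So $d(v,v')\le f_\omega(v)+f_\omega(v')$, and the function
\[
\varphi_\omega(p)=\sup_v\bigl(d(p,v)-f_\omega(v)\bigr),\qquad p\in T,
\]
is finite. It is bounded below and convex along geodesics. On an edge,
parametrized by $t\in[0,1]$, it has the form $\max\{a+t,\,b-t\}$ with
$a,b\in\Z$. It therefore attains its minimum at some vertex or midpoint
$p_\omega$. All slopes are $\pm1$, so convexity gives
\[
\varphi_\omega(p)=\varphi_\omega(p_\omega)+d(p_\omega,p)
\qquad\text{for all }p\in T.
\]
In particular $p_\omega$ is unique, and hence depends equivariantly on
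$\omega$.

Chambers $\omega$ and $\omega'$ as in the statement make different selections
at exactly $n_i$ edges. So $|f_\omega-f_{\omega'}|\le n_i$, and hence
$|\varphi_\omega-\varphi_{\omega'}|\le n_i$. We conclude that
\[
2d(p_\omega,p_{\omega'})
=(\varphi_\omega-\varphi_{\omega'})(p_{\omega'})
+(\varphi_{\omega'}-\varphi_\omega)(p_\omega)\le 2n_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{formula}]
Orient the edges of $T$ invariantly. For a midpoint $p$ let $p^-$ and $p^+$ be
the initial and terminal vertices of its edge. For a vertex $p$ put
$p^\pm=p$. Comparing the contribution of each edge to the two sides shows that
\[
d(p^-,q^-)+d(p^+,q^+)=2d(p,q)
\]
for all vertices or midpoints $p$ and $q$. Put
$d_i^\pm=d(p_\omega^\pm,p_{\omega'}^\pm)$, where $\omega$ and $\omega'$ are
adjacent along a plane over $\Sigma_i$. Lemma~\ref{center} gives
$d_i^-+d_i^+\le 2n_i$. By \eqref{count} one of the two signs, say $+$,
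satisfies
\[
\sum_i d_i^+\,|\chi(\Sigma_i)|\le\sum_{e\in T/G}x(e).
\]

Take a thin invariant tubular neighborhood of $\widetilde\Sigma$, and define a
resolution $u'$ as follows. The part of a chamber $\omega$ outside the
neighborhood is mapped to the vertex $p_\omega^+$. Each normal interval of the
neighborhood is mapped at constant speed onto the geodesic between the images
of its endpoints.

The dual surface $F$ of $u'$ lies in the tubular neighborhood of $\Sigma$, and
normal projection makes it a covering of degree $d_i^+$ over $\Sigma_i$. Like
every dual surface it is two-sided. So $F$ is incompressible and
\[
\chi_-(F)=\sum_i d_i^+\,|\chi(\Sigma_i)|\le\sum_{e\in T/G}x(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{covers}]
Let $\widehat G=\pi_1(\widehat M)$. By Lemma~\ref{finite}, passing from $G$ to
$\widehat G$ multiplies $x(e)$ by the index $[G_e:G_e\cap\widehat G]$. As $e$
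runs through representatives of the $\widehat G$--orbits in a single
$G$--orbit, these indices add up to $d$. Now apply Proposition~\ref{formula} to
$M$ and to $\widehat M$.
\end{proof}

\section{Rank and genus}\label{sec:rank}

It remains to estimate $x(e)$. This takes place in a single covering space,
where there is no difficulty with self-intersections.

\begin{Lemma}\label{bounds}
Let $e$ be an edge with $x(e)>0$ and let $v$ be an endpoint of $e$. Then
\[
x(e)\le\rank G_e-2\qquad\text{and}\qquad x(e)\le2\rank G_v-2 .
\]
\end{Lemma}

\begin{proof}
In each inequality we may assume that the group concerned is finitely
generated. Let $H$ be the half-tree of $e$ that does not contain $v$, and put
$W=u^{-1}(H)/G_e$. Since $x(e)>0$, the surface $F_e=\partial W$ is not
null-homologous in $M_{G_e}$.

\smallskip
\textbf{The edge group.} Choose a core $N\subset M_{G_e}$ with $F_e$ in its
interior. Then $\partial N$ is the disjoint union of the closed surfaces
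$S_+=\partial N\cap W$ and $S_-=\partial N-W$, and each of them is homologous
to $F_e$. In particular $\partial N\ne\emptyset$ and $H_2(N)\neq0$, so $N$ is
not a ball. Therefore
\[
2x(e)\le\chi_-(S_+)+\chi_-(S_-)=-\chi(\partial N)=-2\chi(N).
\]
Finally $-\chi(N)=\dim H_1(N)-\dim H_2(N)-1\le\rank G_e-2$.

\smallskip
\textbf{The vertex group.} For $g\in G_v-G_e$ the half-trees $H$ and $gH$ are
disjoint. So $W$ also embeds as a region in $M_{G_v}$. Choose a core
$N\subset M_{G_v}$ that contains $F_e=\partial W$ in its interior. Then
$S=\partial N\cap W$ is a union of components of $\partial N$, and $W\cap N$ is
a compact manifold with boundary $F_e\sqcup S$. Viewing $W$ again inside
$M_{G_e}$, we see that $S$ is homologous to $F_e$ there. Thus
$0<x(e)\le\chi_-(S)$. In particular $N$ is neither closed nor a ball, and
\[
x(e)\le-\chi(\partial N)=-2\chi(N)\le2\dim H_1(N)-2\le2\rank G_v-2 .\qedhere
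\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ be the Bass--Serre tree of the splitting. It has one orbit of edges,
and there is an edge $e$ with an endpoint $v$ such that $G_e=C$ and $G_v=A$.
Proposition~\ref{formula} gives an incompressible dual surface $F$ with
$-\chi(F)=x(e)$. It is non-empty because the splitting is non-trivial. Its
components have genus at least $2$ because $M$ is hyperbolic. So $x(e)>0$, and
the two inequalities follow from Lemma~\ref{bounds}. Since $F$ lifts to $M_C$,
the group of each component is conjugate into $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $g$ be the least genus of a connected incompressible surface in $M$. Such a
surface splits $G$ non-trivially over a group of rank $2g$. Conversely, let $G$
split non-trivially over $C$. We must show that $\rank C\ge2g$. By
\cite[Proposition~2.3.1]{CS} there is a connected incompressible surface $F$
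whose group, after conjugation, lies in $C$. By the torus theorem and
Thurston's hyperbolization theorem for Haken manifolds \cite{Ja,Th2}, one of
the following cases occurs.

\smallskip
\textbf{Case 1: $M$ is hyperbolic.} The inequality follows from
Theorem~\ref{main}.

\smallskip
\textbf{Case 2: $M$ contains an incompressible torus.} Here $g=1$. The group
$C$ contains $\pi_1(F)$, so it is not cyclic.

\smallskip
\textbf{Case 3: $M$ is Seifert fibered and contains no incompressible torus.}
The base is a sphere with three cone points, and $F$ is a fiber of a fibration
of $M$ over the circle \cite[Chapter~VI]{Ja}. So $\pi_1(F)$ is normal in $G$
with quotient $\Z$. It fixes one edge of the Bass--Serre tree, and hence all of
them. The quotient $\Z$ acts without a fixed vertex and without inversions, so
it acts freely. Thus $C=\pi_1(F)$ and $\rank C\ge2g$.
\end{proof}

\begin{Remark}
The method gives no information on Question~\ref{q1}. A handlebody in $M$ is
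equivalent to the empty cut, so minimization makes a Heegaard surface
disappear. To decide whether a $2$--generated hyperbolic manifold has Heegaard
genus $2$ along these lines, one would need an analogue of
Lemma~\ref{exchange} for one-parameter families of compressible surfaces. We do
not have one.
\end{Remark}

\end{document}
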